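\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\UT}{\mathrm{UT}}
\newcommand{\Fbar}{\overline{F}}

\title{On $L$-space knots and Anosov surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A knot of genus $g$ with a positive $L$-space surgery is fibered, and
its $L$-space surgeries are those of slope at least $2g-1$. We
construct Anosov flows on surgeries below this threshold. For every
fibered knot of genus $g\geq 5$ in an integral homology sphere, $p/q$
surgery carries an Anosov flow provided that $p$ divides $q(2g-1)-1$ and
$|p/q|$ is small. In particular, this holds for $\pm1/q$ surgery when $q$ is
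large. For closures of positive braids, and hence for Berge's
knots, no smallness assumption is needed, and the slopes obtained
accumulate at $2g-1$. Another consequence is that every closed, oriented
three-manifold contains a knot with infinitely many surgeries which
carry Anosov flows.
\end{abstract}

\maketitle

\section{Introduction}

In~\cite{OSLens}, Ozsv\'ath and Szab\'o introduced $L$-spaces and
computed the knot Floer homology of any knot in $S^3$ with a positive
$L$-space surgery. Such a knot is now called an {\em $L$-space
knot}. Their computation led to the theorem that $L$-space knots are
fibered~\cite{Ni}. If $K$ is an $L$-space knot of genus $g\geq 1$, then
$S^3_r(K)$ is an $L$-space precisely when $r\geq
2g-1$~\cite{OSRational}.

One would like a geometric reason why the remaining surgeries are not
$L$-spaces. An $L$-space has no co-oriented taut
foliation~\cite{OSGenus,Bowden,KR}, and the $L$-space
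conjecture~\cite{BGW,Juhasz} predicts a converse. Roberts~\cite{Roberts}
constructed taut foliations on the surgeries of small slope on a fibered
knot. For closures of positive braids, Krishna~\cite{Krishna} constructed
them for $r<g+1$ when $g\geq2$, and Nie~\cite{Nie} recently reached the
full range $r<2g-1$.

Here we look for a much more rigid structure, an Anosov flow. Its weak
stable and unstable foliations are a transverse pair of taut
foliations. Anosov flows were known on surgeries on some special knots:
Seifert fibered surgeries which cover unit tangent bundles, and certain
surgeries on knots whose monodromy has no interior singularities, the first
being Goodman's integral surgeries on the figure eight
knot~\cite{Goodman}. We show that they occur for essentially all fibered
knots.

Throughout, an {\em Anosov flow} means a smooth, transitive Anosov
flow whose weak stable and unstable foliations are orientable. Slopes on a
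fibered knot are measured against the boundary of the fiber, and are written
$p/q$ with $q\geq 1$.

\subsection{Fibered knots}

\begin{theorem}
\label{thm:Fibered}
Let $K$ be a fibered knot of genus $g$ in a closed, oriented
three-manifold $Y$. Suppose that one of the following holds:
\begin{enumerate}
\item $g\geq 5$, and the plane field tangent to the fibers is a trivial
bundle over the exterior of $K$;
\item $g\geq 2$, $Y=S^3$, and the fiber is obtained from a disk by
successively plumbing Hopf bands, of either sign.
\end{enumerate}
Then there is an $\epsilon>0$ such that $Y_{p/q}(K)$ carries an Anosov
flow whenever
$$p \text{ divides } q(2g-1)-1 \qquad\text{and}\qquad |p/q|<\epsilon.$$
\end{theorem}

If $Y$ is an integral homology sphere, the exterior of $K$ has $H^2=0$, so the
triviality hypothesis is automatic. The divisibility condition always
holds for $p=\pm1$. This gives:

\begin{cor}
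\label{cor:HomologySpheres}
Let $K\subset S^3$ be a fibered knot of genus at least five, for instance an
$L$-space knot of genus at least five. Then all but finitely many of the
homology spheres $S^3_{\pm1/q}(K)$ carry Anosov flows.
\end{cor}

When $K$ is hyperbolic, so are all but finitely many of these manifolds.

\begin{cor}
\label{cor:Every}
Every closed, connected, oriented three-manifold contains a knot with infinitely
many Dehn surgeries which carry Anosov flows.
\end{cor}

The divisibility condition has appeared before. Hu~\cite{Hu} found
congruences of this form when deciding whether a taut foliation which extends over
a Dehn filling has vanishing Euler class. The weak foliations of our flows
do have vanishing Euler class, since the flow is tangent to them.

\subsection{Positive braids and the $L$-space threshold}

For positive braids we can dispense with $\epsilon$.

\begin{theorem}
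\label{thm:Braids}
Let $K\subset S^3$ be a knot of genus $g\geq 2$ which is the closure of a
positive braid. Then $S^3_{p/q}(K)$ carries an Anosov flow for every
$q\geq 1$ and every divisor $p$, positive or negative, of $q(2g-1)-1$.
\end{theorem}

Thus every homology sphere obtained by non-trivial surgery on such a knot
carries an Anosov flow, and so do the surgeries of slopes
$$\pm(2g-2),\qquad \pm\left(2g-1-\tfrac12\right),\qquad
\pm\left(2g-1-\tfrac13\right),\qquad \dots$$
Up to reflection, the closures of positive braids include the torus knots and
Berge's knots (see~\cite{Yamada}). They also include all but one of the
$L$-space knots in the census of cusped hyperbolic
manifolds~\cite{BakerKegel}. For these knots, the threshold found by Floer homology
has a dynamical description.

\begin{cor}
\label{cor:Threshold}
Let $K$ be an $L$-space knot of genus $g\geq 2$ which is the closure of a
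positive braid. Then
$$\sup\{r\in\Q : S^3_r(K)\text{ carries an Anosov flow}\}=2g-1,$$
and the supremum is not attained.
\end{cor}

\subsection{The method}

Let $F$ be the fiber. Writing the monodromy as a product of Dehn twists
exhibits $Y_{p/q}(K)$ as surgery on a link in a Seifert fibered space,
namely the $p/q$ filling of $F\times S^1$. The divisibility condition says that
this space covers the unit tangent bundle of a hyperbolic orbifold, so it
carries a lift of the geodesic flow. We arrange for the link to consist of
closed orbits, and then apply the surgery of Goodman and
Fried. When $p/q$ is small the cover has many sheets, and the twists can be
given separate sheets. For positive braids we fit all the twists into a single
sheet, using a flat structure on $F$.

Surgery on geodesic flows goes back to Handel and
Thurston~\cite{HandelThurston}. Bowden and Mann~\cite{BowdenMann} performed
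it on lifts of geodesics to fiberwise covers. The closest work to ours is that of
B\'eguin, Bonatti, Ma and Yu~\cite{BBMY}, who interpret
surgery on a closed orbit lying in a fiber as a Dehn twist, and so construct Anosov
flows on many closed fibered three-manifolds.
Part~(1) of Theorem~\ref{thm:Fibered} depends on a generation theorem of Calderon and
Salter~\cite{CalderonSalter}.

\subsection{Further remarks}

These results do not settle the two main problems which grew out
of~\cite{OSLens}. They give no information on Berge's conjecture, and they
concern only a discrete set of the non-zero slopes covered by the $L$-space
conjecture. We do not know whether
Theorem~\ref{thm:Braids} holds for all $L$-space knots.

The reader should also know of a conflict with the literature. The construction works in
genus one as well, where it produces Anosov flows on some non-integral surgeries on the
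figure eight knot. As we understand it, the classification in~\cite{Yu}
asserts that there are no such flows. We have not traced the source of the
discrepancy. This case of the construction takes only a few lines, and we
write it out in Section~\ref{sec:Examples} so that it can be checked directly.

\subsection{Organization}
In Section~\ref{sec:Geodesic} we collect the facts we need about geodesic
flows. In Section~\ref{sec:Proof} we give a criterion for the existence of an Anosov
surgery, and deduce Theorem~\ref{thm:Fibered} and
Corollary~\ref{cor:Every}. In Section~\ref{sec:Braids} we prove
Theorem~\ref{thm:Braids} and Corollary~\ref{cor:Threshold}. Finally, in
Section~\ref{sec:Examples} we discuss torus knots and knots of genus one.

\section{Geodesic flows}
\label{sec:Geodesic}

A closed orbit $\gamma$ of an Anosov flow has a preferred longitude
$\ell$, cut out by its local weak stable manifold. Write $m$ for its meridian. We
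use the following theorem of Goodman~\cite{Goodman} and
Fried~\cite{Fried}. See also Shannon~\cite{Shannon}, who proved that the flows
given by Fried's construction can be made smooth.

\begin{theorem}[Goodman, Fried]
\label{thm:Fried}
Let $\gamma_1,\dots,\gamma_N$ be distinct closed orbits of an Anosov flow on a
closed, oriented three-manifold, and let $n_1,\dots,n_N$ be arbitrary integers. Then
the manifold obtained by surgery on the $\gamma_i$ along the slopes
$m_i+n_i\ell_i$ carries an Anosov flow.
\end{theorem}

The new flow is orbit equivalent to the old one away from the $\gamma_i$, so
transitivity is preserved. Orientability of the foliations is preserved as well,
since the orientations are consistent around both $m_i$ and $\ell_i$.

Let $F$ be a compact, oriented surface of genus $g\geq 1$ with one boundary
component, and let $\Fbar$ be the closed surface obtained by attaching a disk with
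center $z$. Let $O_q$ be the orbifold with underlying surface $\Fbar$ and one
cone point of order $q$ at $z$. (When $q=1$ this is just $\Fbar$.) Its Euler
characteristic is $1-2g+1/q$. We assume that $q(2g-1)>1$, and fix a hyperbolic
metric on $O_q$. The unit tangent bundle $\UT O_q$ is a closed Seifert fibered
three-manifold. The geodesic flow on it is Anosov, and its weak stable foliation
is transverse to the circle fibers. We think of points of $\UT O_q$ as tangent
directions.

Angles will be measured counterclockwise, in {\em turns}, so that a full rotation has
angle $1$. A {\em framing} of $F$ is an oriented trivialization of $TF$. It
assigns an angle in $\R/\Z$ to each tangent direction. The {\em winding number} of an
oriented immersed loop is the total change in the angle of its tangent direction.
By the Poincar\'e--Hopf theorem, the winding number of $\partial F$ is $1-2g$.

On the boundary of $F\times \R/\Z$, let $\lambda=\partial F\times\{0\}$ and
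$\mu=\{\mathrm{pt}\}\times\R/\Z$. Let $N_{p/q}$ be the Dehn filling of
$F\times\R/\Z$ along $p\mu+q\lambda$.

\begin{lemma}
\label{lemma:Cover}
Fix a framing of $F$, and suppose that $q(2g-1)-1=jp$ for a non-zero integer
$j$. Define $\pi\colon F\times\R/\Z\to \UT F$ by letting $\pi(x,t)$ be the
direction at $x$ with angle $-jt$. Then $\pi$ extends to a covering map
$N_{p/q}\to \UT O_q$.
\end{lemma}

\begin{proof}
The map $\pi$ is a covering of degree $|j|$. A class in the first homology of the torus
$\partial(\UT F)$ is determined by two integers: the number of times it runs around
$\partial F$, and the number of turns it makes relative to the tangent direction of
$\partial F$.

The loop $\pi(p\mu+q\lambda)$ runs $q$ times around $\partial F$, and makes
$-jp$ turns relative to the framing. Relative to the tangent direction it therefore
makes
$$-jp-q(1-2g)=1$$
turn.

The closure of $\UT O_q-\UT F$ is the solid torus $\UT D/(\Z/q)$, where $D$ is a disk
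uniformizing the cone point. Its meridian is the image of a constant direction
field along $\partial D$. Traverse $\partial D$ clockwise, so as to agree with the
orientation of $\partial F$. The meridian then runs $q$ times around $\partial F$.
The tangent direction makes $-1$ turn in $D$, so the constant field makes
$+1$ turn relative to it.

Thus $\pi$ takes the filling slope of $N_{p/q}$ to the meridian, with degree
one. A covering of tori with this property extends to a covering of solid
tori.
\end{proof}

In particular, $N_{p/q}$ carries an Anosov flow, the lift of the geodesic flow. It is
transitive because it preserves volume. To recognize its closed orbits, we straighten
curves on $O_q$. Set
$$X_q=\left\{\begin{array}{ll}
\Fbar & \text{if $q=1$,}\\
\Fbar-\{z\} & \text{if $q\geq 2$.}
\end{array}\right.$$

\begin{defn}
A finite collection of non-separating simple closed curves in the interior of $F$ is
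{\em $q$-minimal} if any two distinct members are transverse, are not isotopic in
$X_q$, and meet in the least number of points possible for their isotopy classes in
$X_q$.
\end{defn}

\begin{lemma}
\label{lemma:Straighten}
The members of a $q$-minimal collection can be simultaneously isotoped in $X_q$ to
simple closed geodesics of $O_q$, in such a way that any two of them remain transverse
throughout.
\end{lemma}

\begin{proof}
Write $O_q=S/\Gamma$, where $S$ is a closed hyperbolic surface and $\Gamma$ is a finite
group of orientation-preserving isometries. Take $\Gamma$ to be trivial if $q=1$. Let
$a$ be a member of the collection, and orient it. Its preimage in $S$ is an
oriented, $\Gamma$-invariant union of disjoint simple closed curves. These are essential,
since $[a]\neq 0$ in $H_1(\Fbar;\Q)$.

Apply the curve shortening flow to this preimage. By Grayson's
theorem~\cite{Grayson}, each component stays embedded and exists for all time, and along a
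sequence of times it converges smoothly to the geodesic in its homotopy class. The components stay
disjoint by the maximum principle, and their union stays $\Gamma$-invariant.

The union never passes through a fixed point of a non-trivial element
$\gamma\in\Gamma$, because $\gamma$ would then fix an oriented tangent direction. The
limit geodesics miss the fixed points as well. Indeed, they are homotopic to disjoint
simple curves, so no two of them cross. If the limit of a component $C$ contained a fixed point
of $\gamma$, then $\gamma$ would be a half-turn reversing that geodesic. Thus
$\gamma(C)$ would be homotopic to $C$ with its orientation reversed, and projecting to
$\Fbar$ would give $[a]=-[a]$ in $H_1(\Fbar;\Q)$.

The flow therefore descends to an isotopy of $a$ in $X_q$, which brings $a$ as close as we
like, in the $C^1$ sense, to a closed geodesic in $X_q$. This geodesic has no transverse
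self-crossings, and it is traversed once because $[a]$ is primitive. Hence it is simple.

Now flow all the members of the collection at once. By Angenent's
theorem~\cite{Angenent}, the number of intersection points of two distinct solutions does not
increase, and it drops whenever they become tangent. Our intersection numbers
are already minimal in $X_q$, so no tangencies occur. The limit geodesics are
distinct, since they are not isotopic in $X_q$, and so they are transverse. A final
$C^1$-small isotopy completes the proof.
\end{proof}

The {\em tangent link} of a collection of curves is the set of all directions
tangent to one of them. For a $q$-minimal collection this is a link in $\UT O_q$, with
two components over each curve. It is nowhere tangent to the circle fibers, so the fiber
direction gives it a framing, which we call {\em vertical}. We use the same word for the
induced framing on the preimage of this link in $N_{p/q}$.

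\begin{prop}
\label{prop:Orbits}
In the situation of Lemma~\ref{lemma:Cover}, the preimage in $N_{p/q}$ of the tangent
link of a $q$-minimal collection is isotopic to a union of closed orbits. The isotopy
takes the vertical framing to the framing by stable longitudes.
\end{prop}

\begin{proof}
Transverse curves have no tangent direction in common. So the isotopy of
Lemma~\ref{lemma:Straighten} induces an isotopy of tangent links in $\UT O_q$, which
respects the vertical framing and ends at a union of closed orbits of the geodesic flow.
Along a closed orbit, the weak stable leaf is transverse to the fibers. The stable direction
and the fiber direction are thus linearly independent normal vector fields, and they
determine the same framing. Now lift the isotopy to $N_{p/q}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:Fibered}}
\label{sec:Proof}

Let $K\subset Y$ be a fibered knot with fiber $F$. Its exterior is
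$$M_\phi=F\times[0,1]\big/(x,1)\sim(\phi(x),0),$$
where the monodromy $\phi$ is the identity near $\partial F$. The boundary of $M_\phi$ is
$\partial F\times\R/\Z$, and $\mu$ and $\lambda$ are the meridian and longitude of $K$.
Write $\tau_c$ for the right-handed Dehn twist about a curve $c$.

Fix a framing of $F$. An {\em angle function} for a simple closed curve $c$ is a continuous
function $\theta\colon c\to\R$ such that the direction with angle $\theta(x)$ is tangent to $c$
at each $x\in c$. One exists exactly when $c$ has winding number zero, and it may be changed by
adding any multiple of $\frac12$.

\begin{prop}
\label{prop:Criterion}
Suppose that $q(2g-1)-1=jp$ for a non-zero integer $j$, and that
$$\phi=\tau_{c_N}^{n_N}\circ\dots\circ\tau_{c_1}^{n_1},$$
where the $n_i$ are integers and the $c_i$ are members of a $q$-minimal collection, repetitions
being allowed. Suppose that the $c_i$ have angle functions $\theta_i$ with
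\begin{equation}
\label{eq:Schedule}
0<\frac{\theta_i(x)-\theta_k(x)}{j}<1
\qquad\text{whenever $i<k$ and $x\in c_i\cap c_k$.}
\end{equation}
Then $Y_{p/q}(K)$ carries an Anosov flow.
\end{prop}

\begin{proof}
Let $t_i=-\theta_i/j$, and let $\widehat c_i\subset F\times\R/\Z$ be the graph of $t_i$
over $c_i$. Condition~\eqref{eq:Schedule} says that
\begin{equation}
\label{eq:Heights}
0<t_k(x)-t_i(x)<1\qquad\text{whenever $i<k$ and $x\in c_i\cap c_k$,}
\end{equation}
so the curves $\widehat c_i$ are disjoint. By the definition of $\pi$, each of them is a
component of the preimage of the tangent link. Proposition~\ref{prop:Orbits} and
Theorem~\ref{thm:Fried} now show that surgery on $\widehat c_1\cup\dots\cup\widehat c_N\subset N_{p/q}$,
with coefficients $-1/n_i$ relative to the vertical framing, gives a manifold with an
Anosov flow.

It remains to identify this manifold. The constant functions $i/(N+1)$ also
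satisfy~\eqref{eq:Heights}, and these inequalities are preserved by taking convex combinations. The graphs of
$$(1-s)\,t_i+s\,\frac{i}{N+1},\qquad 0\leq s\leq 1,$$
therefore give an isotopy in $F\times\R/\Z$ from our link to the union of the curves
$c_i\times\{i/(N+1)\}$. This isotopy respects the vertical framing, and for a curve in a level
surface the vertical framing agrees with the surface framing.

Surgery on $c\times\{t\}$ with coefficient $-1/n$ relative to the surface framing amounts to cutting along
$F\times\{t\}$ and regluing by $\tau_c^n$. So the surgery turns $F\times\R/\Z$ into $M_\phi$, without
changing the boundary or the curves $\mu$ and $\lambda$. Hence it turns $N_{p/q}$ into $Y_{p/q}(K)$.
\end{proof}

Call a simple closed curve on a framed surface {\em admissible} if it is non-separating and has winding number
zero. The following is part of the main theorem of~\cite{CalderonSalter}.

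\begin{theorem}[Calderon--Salter]
\label{thm:CS}
Let $F$ be a framed compact surface of genus at least five with non-empty boundary. The group of mapping
classes which preserve the framing, up to homotopy relative to $\partial F$, is generated by Dehn twists about
admissible curves.
\end{theorem}

\begin{lemma}
\label{lemma:Admissible}
Under either hypothesis of Theorem~\ref{thm:Fibered}, there is a framing of $F$ for which $\phi$ is a product
of powers of Dehn twists about admissible curves.
\end{lemma}

\begin{proof}
In case~(1), trivialize the tangent bundle along the fibers of $M_\phi$, and restrict to $F$. The resulting
framing is homotopic to its image under $\phi$, and the two agree along $\partial F$. Their difference is thus a class in
$H^1(F,\partial F;\Z)$ which vanishes in $H^1(F;\Z)$. Since $\partial F$ is connected, the natural map between these
groups is injective. So the two framings are homotopic relative to $\partial F$, and Theorem~\ref{thm:CS} applies.

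In case~(2), $\phi$ is a product of twists about the cores of the Hopf bands~\cite{Stallings,Gabai}. Each
plumbing adds a one-handle to the surface, and the new core runs over this handle once. We can therefore extend the framing
over each handle in turn, so that the new core has winding number zero. The cores form a basis for $H_1(F;\Z)$, so they are
non-separating.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm:Fibered}.}
Write $\phi=\tau_{c_N}^{n_N}\circ\dots\circ\tau_{c_1}^{n_1}$ as in Lemma~\ref{lemma:Admissible}; we may assume $N\geq1$. Replace the $c_i$ by
their geodesic representatives for some complete hyperbolic metric on the interior of $F$. They then form a
collection which is $q$-minimal for every $q\geq 2$. Choose angle functions $\theta_i^0$, and a positive integer $L$ with
$|\theta^0_i|<L$ everywhere, for all $i$. None of these choices depends on the slope. Set
$$\epsilon=\frac{1}{3LN}.$$

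Suppose that $q(2g-1)-1=jp$ and $|p/q|<\epsilon$. Then $q\geq 2$. Since $g\geq 2$, we also have
$|j|\geq q/|p|>3LN$. Let
$$\theta_i=\theta_i^0-3Li\cdot\mathrm{sign}(j).$$
If $i<k$ and $x\in c_i\cap c_k$, then
$$\mathrm{sign}(j)\cdot\big(\theta_i(x)-\theta_k(x)\big)$$
differs from $3L(k-i)$ by less than $2L$, so it lies strictly between $0$ and $3LN$. This verifies~\eqref{eq:Schedule},
and Proposition~\ref{prop:Criterion} gives the theorem.
\qed

\vskip.2cm
\noindent{\bf Proof of Corollary~\ref{cor:Every}.}
Since $Y$ is parallelizable and every homotopy class of plane fields contains a contact structure, $Y$ has a contact structure
$\xi$ which is trivial as a bundle. By Giroux's theorem~\cite{Giroux}, $\xi$ is supported by an open book. After stabilizing, we can assume
that the binding $K$ is connected and that the pages have genus at least five. On the exterior of $K$, both $\xi$ and the pages are
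transverse to a Reeb vector field, so the tangent bundle along the pages is isomorphic to $\xi$. Now apply
part~(1) of Theorem~\ref{thm:Fibered} with $p=1$.
\qed

\section{Positive braids}
\label{sec:Braids}

Let $K$ be the closure of a positive word of length $n$ in the generators $\sigma_1,\dots,\sigma_{B-1}$ of the braid group. Number
the letters $h=1,\dots,n$ in the direction of the strands, and say that $h$ lies in {\em column $i$} if the corresponding letter is
$\sigma_i$. Seifert's algorithm gives a fiber surface $F$ for $K$. It consists of disks $D_1,\dots,D_B$, together with a band from $D_i$ to
$D_{i+1}$ for each letter in column $i$. Along the oriented boundary of each disk, the bands are attached in increasing order.

\subsection{A flat structure}

Choose numbers $0<\vartheta_1<\dots<\vartheta_n<\frac12$, and let $m_h$ be the point on the unit circle with angle $\vartheta_h$. Take a short
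tangent segment $s_h$ centered at each $m_h$, and let $\Pi$ be the convex hull of these segments and the origin. If the segments are short
enough, they are disjoint sides of $\Pi$.

Let $D_i$ be a copy of the polygon $(-1)^i\Pi$. For each $h$ in column $i$, glue the side $(-1)^is_h$ of $D_i$ to the side
$(-1)^{i+1}s_h$ of $D_{i+1}$ by a translation. The result is an oriented surface made of the same disks as $F$, joined in the same way and
in the same cyclic orders. After rounding corners, we identify it with $F$. Since the gluings are translations, the standard framing of the
plane induces a framing of $F$.

Suppose that $h<h'$ lie in column $i$. The chord from $(-1)^im_h$ to $(-1)^im_{h'}$ in $D_i$ continues in a straight line into $D_{i+1}$, as the chord
from $(-1)^{i+1}m_{h'}$ to $(-1)^{i+1}m_h$. These two chords form a simple closed curve $c(h,h')$, which runs once over each of the bands $h$ and $h'$.
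Its direction is constant, with angle equal, modulo $\frac12$, to
$$a(h,h')=\frac{\vartheta_h+\vartheta_{h'}}{2}+\frac14.$$
Note that any two of the numbers $a(h,h')$ differ by less than $\frac12$.

Let $h_1<\dots<h_k$ be the letters in one column. We call the curves $c(h_b,h_{b+1})$ the {\em bricks} of the column, and the curves $c(h_1,h_b)$, for $b\geq 2$, its
{\em fan}.

\begin{lemma}
\label{lemma:Minimal}
The bricks of all the columns form a collection which is $q$-minimal for every $q\geq1$. The same is true of the fans.
\end{lemma}

\begin{proof}
Either collection is a basis for $H_1(F;\Z)\cong H_1(\Fbar;\Z)$. So its members are non-separating, and no two are isotopic in $\Fbar$. Two
members in the same column meet only if they share a band, in which case they cross once, at the midpoint of the glued side. Two members in adjacent
columns can meet only in their common disk, where they are chords with distinct endpoints, so they cross at most once. All other pairs are disjoint.
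Curves which cross at most once are in minimal position.
\end{proof}

\subsection{The monodromy}

Let $F_i\subset F$ be the union of $D_i$, $D_{i+1}$ and the bands of column $i$. If there are $k$ such bands, $F_i$ is the fiber surface of the $(2,k)$ torus link. Let
$\phi_i$ be its monodromy, extended by the identity to $F$. The surface $F$ is an iterated Murasugi sum of the $F_i$, so its monodromy is a product of the
$\phi_i$, each occurring once~\cite{Stallings,Gabai}. Since $\phi_i$ and $\phi_{i'}$ commute when $|i-i'|\geq 2$, all such products are conjugate. We may
therefore take
\begin{equation}
\label{eq:Columns}
\phi=\phi_{B-1}\circ\dots\circ\phi_1.
\end{equation}

The next lemma is well known; its two products are lifts of two expressions for the same braid in the generators of~\cite{BKL}. We include a proof, because
the order of the factors is essential.

\begin{lemma}
\label{lemma:Column}
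Let $h_1<\dots<h_k$ be the letters in column $i$, and write $\tau_{b,b'}$ for the right-handed twist about $c(h_b,h_{b'})$. Then
$$\phi_i=\tau_{1,2}\circ\tau_{2,3}\circ\dots\circ\tau_{k-1,k}
=\tau_{1,k}\circ\dots\circ\tau_{1,3}\circ\tau_{1,2}.$$
\end{lemma}

\begin{proof}
Consider first three bands $b<b'<b''$ of the column. With the two disks, they form a torus with one boundary component. Let $u,v,w$ be the homology classes of
$c(h_b,h_{b'})$, $c(h_{b'},h_{b''})$ and $c(h_b,h_{b''})$, oriented so that their chords run counterclockwise around a triangle in $D_i$. Then
$$u+v+w=0,\qquad u\cdot v=v\cdot w=w\cdot u=1.$$
A right-handed twist acts on homology by $\tau_y(x)=x+(y\cdot x)y$. In particular, $\tau_u(v)=-w$. Non-separating curves in this torus are determined by their homology
classes, so
\begin{equation}
\label{eq:Hurwitz}
\tau_{b,b'}\circ\tau_{b',b''}=\tau_{b,b''}\circ\tau_{b,b'}.
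\end{equation}
Since $\tau_{1,b}$ commutes with $\tau_{b',b'+1}$ for $b'>b$, repeated use of~\eqref{eq:Hurwitz} shows that the two products in the statement are equal.

The surface $F_i$ is built by plumbing positive Hopf bands along the bricks, one after another and always from the same side. So $\phi_i$ is either the first product in the
statement or the product of the same twists in the opposite order, and the choice does not depend on $k$. To make the choice, take $k=3$. Rotation about the braid axis
preserves the fiber surface of the closure of $\sigma_1^3$, and induces the map $\rho\colon u\mapsto v\mapsto w\mapsto u$ on its homology. The monodromy must commute
with $\rho$. Now $\tau_u\circ\tau_v$ acts as $-\rho$. On the other hand, $\tau_v\circ\tau_u$ sends $u$ to $u-v$ and $v$ to $u$, and this does not commute with $\rho$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm:Braids}.}
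Write $q(2g-1)-1=jp$. Since $g\geq 2$, we have $j\neq 0$. By Proposition~\ref{prop:Criterion} and Lemma~\ref{lemma:Minimal}, it suffices to
verify~\eqref{eq:Schedule} for a factorization of $\phi$ into twists about the bricks, or about the fans. In~\eqref{eq:Columns}, the columns are applied in increasing order.

Suppose that $j>0$. Factor each $\phi_i$ using its bricks, as in Lemma~\ref{lemma:Column}. Give a brick $c(h,h')$ in column $i$ the constant angle function
$$\theta=a(h,h')-\frac i2.$$
Consider two bricks which meet, and let $\theta$ and $\theta'$ belong to the one applied earlier and the one applied later, respectively. If they lie in the same column, the earlier one has the
larger value of $a$, so $0<\theta-\theta'<\frac12$. Otherwise they lie in columns $i$ and $i+1$, and $\theta-\theta'$ differs from $\frac12$ by less than $\frac12$. In both cases
$$0<\theta-\theta'<1\leq j,$$
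as required.

Suppose that $j<0$. Factor each $\phi_i$ using its fan, and give the curve $c(h,h')$ in column $i$ the angle function
$$\theta=a(h,h')+\frac i2.$$
Within a column, the earlier of two curves now has the smaller value of $a$. The same reasoning as before gives $0<\theta'-\theta<1\leq -j$ for any two curves which meet, and
this is~\eqref{eq:Schedule}.
\qed

\vskip.2cm
\noindent{\bf Proof of Corollary~\ref{cor:Threshold}.}
Taking $p=q(2g-1)-1$ in Theorem~\ref{thm:Braids} gives Anosov flows for the slopes $2g-1-1/q$. The weak stable foliation of an Anosov flow has no compact leaves, so it is taut,
and by our convention it is co-orientable. For $r\geq 2g-1$ the manifold $S^3_r(K)$ is an $L$-space~\cite{OSRational}, and so it has no such
foliation~\cite{OSGenus,Bowden,KR}.
\qed

\section{Torus knots and knots of genus one}
\label{sec:Examples}

\subsection{Torus knots}

By work of Ghys and Barbot~\cite{Ghys,Barbot}, a Seifert fibered space with an Anosov flow is a finite cover of the unit tangent bundle of a hyperbolic orbifold. The Euler characteristic $\chi$ of its base must
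then be an integral multiple of its Euler number $e$. This gives an independent check on the arithmetic in Theorem~\ref{thm:Braids}.

For the $(r,s)$ torus knot we have $2g-1=rs-r-s$. If $p/q<rs$, then $p/q$ surgery has singular fibers of orders $r$, $s$ and $m=rsq-p$, and
$$|e|=\frac{|p|}{rsm},\qquad -\chi=\frac{m(2g-1)-rs}{rsm}.$$
When $q(2g-1)-1=jp$, the last numerator equals $p\,\big(rsj-(2g-1)\big)$. So $|\chi/e|=|rsj-(2g-1)|$ is indeed an integer, for either sign of $p$.

\subsection{Genus one}

Sections~\ref{sec:Geodesic} and~\ref{sec:Proof} apply when $g=1$, provided that $q\geq2$. Let $F$ be a flat square torus with a disk removed, and let $c_1$ and $c_2$ be a horizontal and a
vertical curve. Their angle functions can be taken to be $0$ and $\mp\frac14$. Proposition~\ref{prop:Criterion} then gives Anosov flows on $p/q$ surgery whenever $p$ divides $q-1$, for every monodromy of the form
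$\tau_{c_2}^{n_2}\circ\tau_{c_1}^{n_1}$. This includes both trefoils and the figure eight knot.

The simplest case, $p/q=1/2$, can be described without any of our machinery. Let $O$ be a hyperbolic torus with one cone point of order two. Its unit tangent bundle is the $(0,0,\frac12)$ surgery on the Borromean
rings. Choose two oriented simple closed geodesics on $O$ which cross once. The corresponding closed orbits are the cores of the two $0$-framed solid tori, and their stable longitudes are the meridians of the
corresponding Borromean components. By Theorem~\ref{thm:Fried}, the $(n_1,n_2,\frac12)$ surgery on the Borromean rings carries an Anosov flow for all integers $n_1$ and $n_2$.

For $n_1=n_2=\pm1$ we get the $\frac12$ surgeries on the two trefoils. Up to orientation these are the Brieskorn spheres $\Sigma(2,3,11)$ and $\Sigma(2,3,13)$, which are five-fold and seven-fold covers of unit
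tangent bundles. For $n_1=1$ and $n_2=-1$ we get $\frac12$ surgery on the figure eight knot. This is the example which conflicts with the statement on non-integral slopes in~\cite{Yu}.

\end{document}
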